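\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\U{\mathrm U}\newcommand\SU{\mathrm{SU}}\newcommand\SO{\mathrm{SO}}
\newcommand\Sp{\mathrm{Sp}}\newcommand\GL{\mathrm{GL}}
\newcommand\Z{\mathbb Z}\newcommand\R{\mathbb R}\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}\newcommand\Gbb{\mathbb G}
\newcommand\Rc{\mathcal R}\newcommand\Tc{\mathcal T}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\area}{area}
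\DeclareMathOperator{\df}{def}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wt}{wt}

\title{Wilson loops on compact surfaces as sums over ramified coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Gross--Taylor gauge/string duality for Wilson loops in two-dimensional Yang--Mills theory. For every compact classical group, every closed surface of nonpositive Euler characteristic and positive area, and every family of loops with arbitrary crossings, we identify each coefficient of the large-$N$ expansion with an explicit sum over ramified coverings without folds that span the loops. A covering $X$ has weight $N^{\chi(X)}e^{-\area(X)/2}$ times an explicit factor independent of $N$. For intersecting loops, a closed formula of this kind seems to have been known only in the chiral part of the theory, and only formally. The new step is to invert the Makeenko--Migdal equation, one Fourier mode at a time, at the crossings where the degree of the covering has a saddle. We deduce that cumulants of Wilson loops are sums over connected coverings, we extend the duality to surfaces with boundary and to the plane, and we prove the Yang--Mills/Gromov--Witten duality in higher genus conjectured by Lemoine and Ma\"ida.
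\end{abstract}

\tableofcontents

\section{Introduction}

Let $G_N\subset\GL_N(\C)$ be one of the groups $\U(N)$, $\SU(N)$, $\SO(N)$, $\Sp(N/2)$, and let $\Sigma$ be a closed connected surface of total area $t>0$, orientable or not. The Yang--Mills measure attaches a random holonomy $h_\ell\in G_N$ to each loop $\ell$ in $\Sigma$. Its total mass is the partition function $Z$, which on a torus is the central heat trace
\[
\Tr(e^{\frac t2\Delta_{G_N}})=\sum_{\lambda\in\widehat G_N}e^{-\frac t2c_2(\lambda)}.
\]
The observables of the theory are the Wilson loop expectations. To treat all groups at once, put $\nu=-N$ for $\Sp(N/2)$ and $\nu=N$ otherwise, and write $\Str(h)=\frac\nu N\Tr(h)$. For a family of loops $L=(\ell_1,\ldots,\ell_k)$, set
\[
W(L)=Z\cdot\E\big[\Str(h_{\ell_1})\cdots\Str(h_{\ell_k})\big].
\]

Gross and Taylor \cite{GT,GT2} predicted that the $1/N$ expansion of $W(L)$ is a string theory. It should be a sum over surfaces with boundary $L$, mapped to $\Sigma$ without folds and weighted by their Euler characteristic and their area. Lemoine and Ma\"ida \cite{LM2,LM} proved this when $\Sigma$ is a torus and $L$ is empty. They asked about higher genus and about boundaries, and they singled out Wilson loops on compact surfaces as an open problem that the methods available in the plane are unlikely to reach. The aim of this paper is to solve that problem when $\chi(\Sigma)\le0$.

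\subsection{Large-$N$ expansion of Wilson loops}

In Section~\ref{sec:strings} we define a countable set $\Rc(L)$ of \emph{strings} spanning $L$. A string is a compact surface $X$ with a map to $\Sigma$ that sends its boundary to $L$ and is locally injective away from the preimage of a finite set. Over this set it may have branch points, collapsed tubes and cross-caps, and half-twisted bands at the crossings of $L$. Its area is the area of $\Sigma$ counted with the number of sheets. Its weight $\rho(X)$ is given by the closed formula~\eqref{eq:rho} and does not depend on $N$.

\begin{theorem}[See Theorem~\ref{thm:main}]\label{thm:intro}
Assume that $\chi(\Sigma)\le0$. For each family of classical groups and each $L$ in general position, there is a constant $C$ such that for all $N\ge4$ and all $p\ge0$,
\[
\Big|W(L)-\sum_{\substack{X\in\Rc(L)\\ \chi(X)\ge-p}}\rho(X)\,e^{-\frac12\area(X)}\,\nu^{\chi(X)}\Big|\le\frac{C^{p+1}(2p)!}{N^{p+1}},
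\]
and the sum converges absolutely.
\end{theorem}

Regions of zero area are allowed, so that the theorem covers all loops drawn in an embedded graph (Remark~\ref{rmk:graph}). It rests on an exact identity at finite $N$ and fixed degree, Theorem~\ref{thm:exact}, which holds on every closed surface.

The proof starts from the character expansion, which labels each region of $\Sigma\setminus L$ by a highest weight. The size of this weight will be the number of sheets over the region. Around a crossing, the four sizes read either
\[
(m,m+1,m+2,m+1)\qquad\text{or}\qquad(m,m+1,m,m+1).
\]
If only the first pattern occurs, the projections onto traceless tensors that meet at each vertex are nested, and the group integral counts immersed surfaces. No immersed surface produces the second pattern, which we call a saddle. However, on a fixed labelling the Makeenko--Migdal operator acts by a scalar, and at a saddle this scalar is close to $1$. We may therefore divide by it, and this removes the crossing. Geometrically, the division inserts a twisted band of exponentially distributed area.

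\subsection{Gauge/string duality on compact surfaces}

Much of the geometry that we use was found by physicists, at the level of formal series. Gross and Taylor \cite{GT2} introduced the $\Omega$-points and their tubes, and Minahan \cite{Min} the collapsed handles. Cross-caps appear in \cite{NRS,Ram1}. Cordes, Moore and Ramgoolam \cite{CMR} interpreted the powers of $\Omega$ as Euler characteristics of configuration spaces. Loops without intersections are treated in \cite{GT2,NR,NRS2}. For intersecting loops, general formulas were obtained in the \emph{chiral} theory, which keeps only the polynomial representations \cite{GT2,CMR,Ram2}. Our exponents $e_F$ come from these works. For the full theory, Gross and Taylor gave an algorithm and examples, and further examples with twists are studied in \cite{AKS}. We know of no earlier closed formula in that case.

On the mathematical side, expansions in ramified coverings were proved for the heat kernel on $\U(N)$ \cite{Lev08}, for chiral partition functions \cite{Nov}, and for the partition function of the torus \cite{LM2,LM}. Surface sums of a different kind are known in the plane \cite{PPSY} and on lattices, see \cite{Lem}. Magee \cite{Mag1,Mag2} proved the existence of an expansion at zero area for $\SU(N)$, and introduced traceless tensors into the subject. L\'evy \cite{Lev26}, completing a proposal of Witten \cite{Wit}, wrote $W(L)$ for $\U(N)$ as an explicit sum over highest weights and deduced the Makeenko--Migdal equations from it. Dahlqvist \cite{Dah} combined these tools to prove the convergence of $\U(N)$ and $\SU(N)$ Wilson loops in genus $g\ge2$, as well as the non-chiral expansion of the partition function. Our use of traceless tensors and our truncation of the character expansion follow the strategy of Magee and Dahlqvist. What Theorem~\ref{thm:intro} adds is the Gross--Taylor description of every coefficient.

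Two limitations should be stated. As in the physics literature, the weights $\rho(X)$ are signed. On the sphere and the projective plane we prove the identity at fixed degree, but we do not sum it over the degrees.

\subsection{Connected coverings, boundaries and Gromov--Witten invariants}

The weights are multiplicative over connected components, in a suitable sense. This gives the genus expansion expected of an open string theory.

\begin{theorem}\label{thm:cumulants}
Let $G_N$ be $\SU(N)$, $\SO(N)$ or $\Sp(N/2)$, and assume that $\chi(\Sigma)\le0$. For $k\ge1$ and $p\ge0$, the joint cumulant of the Wilson loops satisfies
\[
\kappa_k\big(\Str(h_{\ell_1}),\ldots,\Str(h_{\ell_k})\big)=\sum_{\substack{X\in\Rc(L)\ \mathrm{connected}\\ \chi(X)\ge-p}}\rho(X)e^{-\frac12\area(X)}\nu^{\chi(X)}+O(N^{-p-1}).
\]
\end{theorem}

Thus the master field is a sum over discs, the fluctuations are Gaussian with a covariance given by annuli, and each coefficient obeys an area law (Corollary~\ref{cor:clt}). In Section~\ref{sec:boundary} we extend Theorem~\ref{thm:intro} to prescribed boundary holonomies. We also show that in the plane the sum over strings is convergent and exact for large $N$. Finally, Corollary~\ref{cor:gw} expresses the expansion of $Z$ in every genus $g\ge1$ through the Gromov--Witten invariants of $\Sigma$, as conjectured in \cite[\S5.2]{LM}.

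\section{Highest weights, traceless tensors and loop equations}

This section collects the representation theory that we need. Following \cite{LM}, we call $A'$, $A$, $B$, $C$, $D$ the types of the unitary, special unitary, odd orthogonal, symplectic and even orthogonal groups. The \emph{unitary types} are $A'$ and $A$. The Lie algebra carries the inner product $N\Tr(\xi^*\xi')$ in the unitary types and $\frac N2\Tr(\xi^*\xi')$ otherwise. The heat kernel is $p_a=\sum_\lambda e^{-\frac a2c_2(\lambda)}d_\lambda\chi_\lambda$. We write $V=\C^N$ and always assume $N\ge4$. The letters $C,c$ denote positive constants that depend only on the surface, the loops and the areas.

\subsection{Wilson loop expectations}

A \emph{loop system} $L=(\ell_1,\ldots,\ell_k)$, with $k\ge0$, is a family of oriented immersed closed curves in $\Sigma$ whose multiple points are transverse double points, called \emph{crossings}. Orientations matter only in the unitary types. The components $F$ of $\Sigma\setminus L$ are the \emph{regions}. They carry areas $a_F\ge0$ with $\sum_Fa_F=t>0$.

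Fix a graph $\Gbb\subset\Sigma$ containing $L$, whose faces are discs and in which the crossings are vertices of degree four. Orient its faces, coherently if $\Sigma$ is orientable, and share each area $a_F$ among the faces $f\subset F$. The Driver--Sengupta formula \cite{Lev10} reads
\begin{equation}\label{eq:DS}
W(L)=\int\prod_i\Str(h_{\ell_i})\prod_fp_{a_f}(h_{\partial f}^{-1})\,dh=\sum_\lambda e^{-\frac12\sum_fa_fc_2(\lambda_f)}W_\lambda(L).
\end{equation}
Here $dh$ is the Haar measure on the edge variables, $\lambda$ runs over the labellings of the faces by elements of $\widehat G_N$, and
\[
W_\lambda(L)=\int\prod_i\Str(h_{\ell_i})\prod_fd_{\lambda_f}\chi_{\lambda_f}(h_{\partial f}^{-1})\,dh.
\]
Reversing the orientation of a face replaces its label by the dual one. By Lemma~\ref{lem:apriori} below, the series in \eqref{eq:DS} converges and is continuous in the areas as long as $t>0$. It defines $W(L)$ when some areas vanish. We have $Z=W(\varnothing)$.

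\begin{remark}\label{rmk:graph}
Let $\gamma_1,\ldots,\gamma_k$ be arbitrary loops in an embedded graph $\Gbb_0$ whose faces are discs. Push them into general position inside a ribbon neighbourhood of $\Gbb_0$, give zero area to the ribbon, and keep the areas of the faces. The resulting system satisfies $W(L)=Z\,\E[\prod_i\Str(h_{\gamma_i})]$. Indeed, take for $\Gbb$ a subdivision of the ribbon. Lassos around its small faces, together with a basis of the fundamental group of the ribbon, form a free basis of $\pi_1(\Gbb)$. Their holonomies are independent and Haar distributed under $dh$. As the small areas tend to $0$, the heat kernels send the lassos to the identity, and the Driver--Sengupta formula for $\Gbb_0$ remains.
\end{remark}

\subsection{The size of a highest weight}

The \emph{size} of $\lambda\in\widehat G_N$ is $|\lambda|=\min_{q\in\Z}\sum_i|\lambda_i-q|$ in the unitary types, and $|\lambda|=\sum_i|\lambda_i|$ otherwise. We shall use two bounds:
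\begin{equation}\label{eq:basic}
c_2(\lambda)\ge\tfrac12|\lambda|,\qquad\sup_N\Tr(e^{\frac a2\Delta_{G_N}})<\infty\quad(a>0).
\end{equation}
The first is Lemma~\ref{lem:casimir}. The second follows from the convergence of the central heat trace as $N\to\infty$ \cite{DL,LM}.

The weights of $V$ have multiplicity one. Hence $V_\lambda\otimes V$ and $V_\lambda\otimes V^*$ are multiplicity free and have at most $N$ components $V_\mu$. Each of them satisfies $\big||\mu|-|\lambda|\big|\le1$ and $d_\lambda/N\le d_\mu\le Nd_\lambda$.

\begin{lemma}\label{lem:apriori}
Fix a face $f_0$ and a label $\mu$. At most $N^C$ labellings with $\lambda_{f_0}=\mu$ have $W_\lambda(L)\ne0$. For each of them, all the sizes are within $C$ of $|\mu|$, and $|W_\lambda(L)|\le N^Cd_\mu^{\chi(\Sigma)}$.
\end{lemma}

\begin{proof}
Consider the tensor product of the two or three representations that run along an edge. Integrating the edge variable gives the orthogonal projection onto its invariant vectors. For this projection to be nonzero, the labels of the two sides, read with coherent orientations, must be equal if the edge is not in $L$. If it is in $L$, one of them must occur in the product of the other with $V$. This proves the first two assertions, and shows that all the dimensions are within a factor $N^C$ of $d_\mu$.

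The space of invariants is then a line. It is spanned by the unit vector $d_{\lambda'}^{-1/2}\iota$, where $\iota$ is the identity of $V_{\lambda'}$ or an isometric embedding $V_{\lambda'}\to V_{\lambda''}\otimes V$. So the edge contributes a factor $d_{\lambda'}^{-1}$, and a copy of $\iota$ or of its conjugate at each end. The components of $\iota$ along an orthonormal basis of $V$ have operator norm at most $1$. The contraction around a vertex is therefore a sum of at most $N^2$ traces of operators of norm at most $1$. Up to powers of $N$, we get at most $d_\mu$ for each face, $d_\mu^{-1}$ for each edge and $d_\mu$ for each vertex.
\end{proof}

\subsection{Traceless tensors}\label{sec:traceless}

We draw tensor contractions as diagrams of wires, which are oriented in the unitary types. In type $C$ we regard $V$ as an odd super vector space, so that permutations of factors carry the Koszul sign and traces are supertraces. The symplectic form is then symmetric and $V$ has dimension $\nu$. With this convention, in every type, a diagram depends only on how its ends are connected, and a closed wire carrying $h$ has value $\Str(h)$. We write $\Str$ for all traces taken in this sense. The product $d_\lambda\chi_\lambda$ is unaffected, since both factors change by the same sign.

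Let $S$ be a finite set of cardinality $n\le N/4$. In the unitary types its elements carry signs, $n_+$ positive and $n_-$ negative, and we put $w=n_+-n_-$. Let $\Aut S$ be the group of its (sign-preserving) permutations. Let $V^S$ be the tensor product of copies of $V$ indexed by $S$, with $V^*$ for the negative elements. The space $H_S\subset V^S$ of \emph{traceless tensors} is the common kernel of the contractions of two factors. By Weyl's construction \cite{Wey,KT,Koi},
\begin{equation}\label{eq:weyl}
H_S=\bigoplus_\lambda M_\lambda\otimes V_\lambda
\end{equation}
as a representation of $\Aut S\times G_N$, where $M_\lambda$ runs once through the irreducible representations of $\Aut S$. As $S$ runs through the isomorphism classes of cardinality $n$, each $V_\lambda$ of size $n$ is obtained once. In type $A'$ this holds after tensoring by $\det^q$ for a unique $q\in\Z$, which we call the \emph{charge}. The complement of $H_S$ in $V^S$ contains only the sizes $n-2,n-4,\ldots$ Hence there is a unique equivariant projection $\Pi_S$ onto $H_S$, and it is compatible with bijections and with transposition.

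By a \emph{central element} $z=\sum_\sigma z(\sigma)\sigma$ we mean a family of central elements of the algebras $\C[\Aut S]$, compatible with isomorphisms of $S$. We write $z(\lambda)$ for its eigenvalue on $M_\lambda$, so that $|z(\lambda)|\le\sum_\sigma|z(\sigma)|$. Let $K$ be the sum of the transpositions of $\Aut S$, whose eigenvalue is the total content. Put $\eta=0$ in the unitary types and $\eta=1$ otherwise. The formulas for Casimir numbers in \cite[\S2.3]{LM} become
\begin{equation}\label{eq:casimir}
c^0=n+\frac{2K-\eta n}{\nu},\qquad
c_2=\begin{cases}c^0&\text{in types }B,C,D,\\ c^0-w^2/N^2&\text{in type }A,\\ c^0+q^2+2qw/N&\text{in type }A'.\end{cases}
\end{equation}
In type $C$, the Koszul sign transposes the Young diagram and changes the sign of $K$.

The other central element that we need is
\[
\omega=\sum_{\sigma\in\Aut S}\Str_{H_S}(\sigma)\,\sigma^{-1},\qquad\omega(\lambda)=\frac{|\Aut S|\,\Str_{V_\lambda}(1)}{\dim M_\lambda}\neq0.
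\]
From \eqref{eq:weyl} and the orthogonality of characters of $\Aut S$, we get, for every central $z$,
\begin{equation}\label{eq:facevertex}
\sum_\lambda z(\lambda)d_\lambda\chi_\lambda(h)=\frac{\Str_{H_S}(\omega zh)}{|\Aut S|},\qquad\Str_{H_S}(\omega^{-1}\sigma)=\mathbf 1_{\{\sigma=1\}}.
\end{equation}

\begin{definition}
A \emph{capping} of $\sigma\in\Aut S$ is a $\sigma$-invariant partial matching $\kappa$ of $S$. In the unitary types it must match opposite signs. An orbit of matched pairs either joins two cycles of equal length, and is called a \emph{tube}, or matches the antipodal elements of one even cycle, and is called a \emph{cross-cap}. The unmatched cycles are the \emph{discs}. We put
\[
\sgn\kappa=(-1)^{\#\text{tubes}+\#\text{cross-caps}},\qquad\df\kappa=n-\#\text{discs}.
\]
\end{definition}

The identities of Littlewood and Koike \cite{KT,Koi} state that, in degrees at most $N/4$, the Frobenius characteristic of the class functions $\sigma\mapsto\Tr_{H_S}(\sigma U)$, for $U\in G_N$, is
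\[
\exp\sum_{l\ge1}\frac1l\Big(\Tr(U^l)p_l-\frac{p_l^2\pm p_{2l}}2\Big)\qquad\text{or}\qquad\exp\sum_{l\ge1}\frac1l\Big(\Tr(U^l)p_l+\Tr(U^{-l})\bar p_l-p_l\bar p_l\Big).
\]
Here $p_l,\bar p_l$ are power sums. The first formula holds with $+$ for $\SO(N)$ and $-$ for $\Sp(N/2)$, and the second holds in the unitary types. Passing to supertraces in type $C$ replaces $p_l$ by $-p_l$. The exponential formula then gives, in every type,
\begin{equation}\label{eq:littlewood}
\Str_{H_S}(\sigma U)=\sum_\kappa\sgn\kappa\prod_{\text{discs}}\Str(U^{\pm l}),
\end{equation}
where $l$ is the length of the cycle and $\pm$ its sign. In particular
\begin{equation}\label{eq:Omega}
\omega=\nu^n\Omega,\qquad\Omega=\sum_{\sigma,\kappa}\sgn\kappa\;\nu^{-\df\kappa}\,\sigma.
\end{equation}
The only term with $\df\kappa=0$ is the identity with the empty matching.

\subsection{The loop equation for a fixed labelling}

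Let $v$ be a crossing, with adjacent faces $f_1,\ldots,f_4$ in cyclic order. There are two ways of smoothing $L$ at $v$. We call $L^{13}$ the one that joins $f_1$ to $f_3$, and $L^{24}$ the other. Each is a loop system in a graph with the same faces as $\Gbb$, obtained by splitting $v$ into two vertices joined by a new edge. By invariance of the Haar measure, the variable of this edge may be set to $1$.

The next lemma is the Makeenko--Migdal equation \cite{MM,KK,DGHK} for a single Fourier mode; for $\U(N)$, compare \cite{Lev26}.

\begin{lemma}\label{lem:MM}
In types $A',B,C,D$, every labelling satisfies
\[
\frac\nu2\big(c_2(\lambda_{f_2})+c_2(\lambda_{f_4})-c_2(\lambda_{f_1})-c_2(\lambda_{f_3})\big)W_\lambda(L)=W_\lambda(L^{13})-W_\lambda(L^{24}).
\]
In type $A'$, the smoothing that does not respect the orientation of $L$ is omitted.
\end{lemma}

\begin{proof}
Integrate the edge variables as in Lemma~\ref{lem:apriori}. The three terms differ only by the contraction at $v$. Write $V_i=V_{\lambda_{f_i}}$, using a local orientation, and let $V_a,V_b\in\{V,V^*\}$ be carried by the two strands. The four half-edges give intertwiners
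\[
V_3\to V_2\otimes V_b,\qquad V_2\to V_1\otimes V_a,\qquad V_1\otimes V_b\to V_4,\qquad V_4\otimes V_a\to V_3.
\]
The first two compose to a map $\phi:V_3\to V_1\otimes V_a\otimes V_b$, and the last two to a map $\psi$ in the opposite direction. For $L$, the contraction at $v$ is $\Str(\psi\phi)$.

Let $(\xi_j)$ be an orthonormal basis of the Lie algebra, and let $C_I$ be the Casimir operator $-\sum_j\xi_j^2$ acting diagonally on the factors listed in $I$. Inserted between $\psi$ and $\phi$, the operators $C_1$, $C_{1a}$, $C_{1ab}$, $C_{1b}$ act as the Casimir numbers of $V_1$, $V_2$, $V_3$, $V_4$ respectively. Moreover,
\[
\tfrac12(C_{1a}+C_{1b}-C_1-C_{1ab})=\sum_j1\otimes\xi_j\otimes\xi_j=\frac1\nu\,1\otimes(\mathsf E-\mathsf T).
\]
Here $\mathsf T$ exchanges $V_a$ and $V_b$, and $\mathsf E$ contracts them and creates them again. The last equality is the standard formula for the Casimir tensor. For $\U(N)$, one keeps only $\mathsf T$ if $V_a=V_b$, and only $\mathsf E$ otherwise. Inserting $\mathsf E$ closes the corners $f_2$ and $f_4$ and gives $L^{13}$. Inserting $\mathsf T$ gives $L^{24}$.
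\end{proof}

\section{Counting coverings with boundary}

We now show that, in the absence of saddles, the integrals $W_\lambda(L)$ count immersed surfaces. The result plays the role that Frobenius' formula for Hurwitz numbers plays for the partition function.

A \emph{degree function} $n$ assigns an integer $n_F\ge0$ to each region, in such a way that the values on the two sides of every arc of $L$ differ by exactly one. A crossing is a \emph{saddle} of $n$ if the values around it are $(m,m+1,m,m+1)$ for some $m$. Otherwise they are $(m,m+1,m+2,m+1)$. We put
\[
\|n\|=\max_Fn_F,\qquad N_n=4(\|n\|+1)^2.
\]
For $N\ge N_n$, let $\Lambda_n$ be the finite set of labellings such that $|\lambda_f|=n_F$ for $f\subset F$, with zero charges in type $A'$. If $W_\lambda(L)\neq0$, the labels of the faces of a region $F$ agree up to duality, and we write $\lambda_F$ for any of them.

Suppose that $n$ has no saddle. Assign each point of $\Sigma$ to the adjacent region where $n$ is largest, and let $F^+$ be the set of points assigned to $F$. It is a union of open cells of $\Gbb$. We denote by $e_F$ its Euler characteristic with compact support, that is, the alternating count of these cells. Thus $\sum_Fe_F=\chi(\Sigma)$.

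\begin{definition}
Let $Q\subset\Sigma\setminus L$ be finite, and let $\Sigma_Q$ be the complement of small open discs around its points. A \emph{covering spanning $L$ and punctured at $Q$} is a compact surface $Y$, possibly empty or disconnected, with a continuous locally injective map $\pi:Y\to\Sigma_Q$. We require that $\partial Y$ consists of $\pi^{-1}(\partial\Sigma_Q)$ and of $k$ further circles that parametrize $\ell_1,\ldots,\ell_k$. In the unitary types, $Y$ is oriented and induces the orientation of the loops. Isomorphisms are homeomorphisms that commute with $\pi$ and preserve the orientation, if there is one.
\end{definition}

Over each region, $\pi$ is an ordinary covering. Its numbers of sheets form a degree function without saddles, and counting cells gives
\begin{equation}\label{eq:RH}
\chi(Y)=\sum_Fn_F\big(e_F-|Q\cap F|\big).
\end{equation}
We take the points of $Q$ inside the faces of $\Gbb$. In the unitary types, a sheet over a face has sign $+$ if $\pi$ preserves the orientation there, and $-$ otherwise. The monodromy $\sigma_x(Y)$ around $x\in Q$ is then an automorphism of the fibre, defined up to conjugation.

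\begin{proposition}\label{prop:count}
Let $n$ be a degree function without saddles and let $N\ge N_n$. For each $x\in Q$, let $z_x$ be a central element and let $f(x)$ be the face containing $x$. Then
\begin{equation}\label{eq:count}
\sum_Y\frac1{|\Aut Y|}\prod_{x\in Q}z_x(\sigma_x(Y))=\sum_{\lambda\in\Lambda_n}W_\lambda(L)\prod_F\omega(\lambda_F)^{-e_F}\prod_{x\in Q}z_x(\lambda_{f(x)}),
\end{equation}
where $Y$ runs over the isomorphism classes of coverings of degree $n$ spanning $L$ and punctured at $Q$.
\end{proposition}

\begin{proof}
We compute the right-hand side. Assign each edge of $\Gbb$ to a side of maximal degree, and each vertex to a corner of maximal degree. If the face $f$ receives $i_f$ edges and $j_f$ vertices, then $e_F=\sum_{f\subset F}(1-i_f+j_f)$. Since $\omega(\lambda)$ is invariant under duality, we may replace the product over regions by $\prod_f\omega(\lambda_f)^{-1+i_f-j_f}$.

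\emph{Step 1: faces.} By \eqref{eq:facevertex}, the sum over the label of $f$ gives
\[
\sum_{S_f}\frac1{|\Aut S_f|}\Str_{V^{S_f}}\Big(\Pi_{S_f}\,\omega^{i_f-j_f}\,h_{\partial f}^{-1}\prod_{x\in Q\cap f}z_x\Big),
\]
where $S_f$ runs over the isomorphism classes of the prescribed cardinality. Draw this trace as a cable of wires running along $\partial f$. The operators $\Pi_{S_f}$ and $\omega$ commute with everything on the cable. We put a projection on every side and at every corner, one factor $\omega$ on each side that received an edge, and one factor $\omega^{-1}$ at each corner that received a vertex. We expand $z_x=\sum_{\sigma_x}z_x(\sigma_x)\sigma_x$ and put the product of the $\sigma_x$ at one fixed corner. Each loop of $L$ is drawn as a single wire.

\emph{Step 2: edges.} Consider an edge outside $L$. Its two sides carry $H_S\otimes H_{S'}$, where the signs now record the directions of the wires along the edge. Let $\beta:S\to S'$ be a bijection, which pairs opposite directions in the unitary types. Joining the wires according to $\beta$ and projecting gives an invariant vector $\iota_\beta$ and an invariant linear form $\iota_\beta^\vee$. By \eqref{eq:weyl}, the $\iota_\beta$ form a basis of the invariants. Moreover $\iota_\beta^\vee\iota_{\beta'}=\Str_{H_S}(\beta^{-1}\beta')$, which is the matrix of multiplication by $\omega$. The Haar integral over the edge is therefore
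\begin{equation}\label{eq:edge}
\sum_\beta\omega^{-1}\iota_\beta\,\iota_\beta^\vee,
\end{equation}
where $\omega^{-1}$ may act on either side.

Consider now an edge in $L$. Adjoin the wire $*$ of the loop to the side $S$ of lower degree, so that $|S\sqcup*|=|S'|$. The complement of $H_{S\sqcup*}$ in $V^{S\sqcup*}$ contains only sizes smaller than $|S'|$. Hence all the invariants of $V^{S\sqcup*}\otimes H_{S'}$ lie in $H_{S\sqcup*}\otimes H_{S'}$, and \eqref{eq:edge} holds with $S\sqcup*$ in place of $S$. In both cases, the factor $\omega^{-1}$ cancels the factor $\omega$ placed on the edge in Step 1.

\emph{Step 3: vertices.} Once the $\sigma_x$ and the $\beta$ are fixed, the diagram splits into one closed diagram for each vertex $v$. Let $S$ be the set of wires at the corner that received $v$. At each other corner, count with its wires the wire of every strand of $L$ through $v$ that has this corner on its lower side. Since $v$ is not a saddle, this gives a cable of exactly $|S|$ wires going once around $v$. Along it we meet bijections, one factor $\omega^{-1}$, the projection $\Pi_S$, and projections $\Pi_{S''}\otimes1$ on subsets $S''$ of the wires. A traceless tensor is traceless in any subset of its factors, so $(\Pi_{S''}\otimes1)\Pi_S=\Pi_S$. The diagram thus equals $\Str_{H_S}(\omega^{-1}\sigma_v)$, where $\sigma_v$ is the composition of the bijections. By \eqref{eq:facevertex}, this is $\mathbf 1_{\{\sigma_v=1\}}$.

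\emph{Step 4: gluing.} We have shown that the right-hand side of \eqref{eq:count} equals
\begin{equation}\label{eq:labelled}
\sum_{(S_f)}\prod_f\frac1{|\Aut S_f|}\sum_{(\sigma_x),(\beta)}\prod_xz_x(\sigma_x)\prod_v\mathbf 1_{\{\sigma_v=1\}}.
\end{equation}
The $\sigma_x$ define a covering of each punctured face with fibre $S_f$, whose boundary over $\partial f$ consists of the wires of the cable. Glue these coverings along the edges according to the $\beta$. A wire paired with the wire of a loop is left free. The condition $\sigma_v=1$ says exactly that the result consists, over a neighbourhood of $v$, of discs mapped homeomorphically and of one half-disc for each strand through $v$. In the unitary types, orient each piece so that its boundary runs against its wires. Paired wires have opposite directions, so these orientations agree with each other and with $L$.

The terms of \eqref{eq:labelled} with all $\sigma_v=1$ are therefore the coverings $Y$ together with an identification of one fibre over each face with $S_f$. The group $\prod_f\Aut S_f$ changes these identifications, with stabilizer $\Aut Y$. This proves \eqref{eq:count}.
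\end{proof}

\section{Random surface representation}\label{sec:strings}

We now define the strings and their weights. We then state the duality at fixed degree and with the two cutoffs considered in \cite{LM}, and prove these statements.

\subsection{Integration over Hurwitz spaces with twists}

\begin{definition}\label{def:string}
A \emph{string} spanning $L$ consists of the following data.
\begin{enumerate}
\item A degree function $n$. We denote by $\Tc$ its set of saddles.
\item A smoothing of $L$ at each $v\in\Tc$, which respects the orientation in the unitary types. It is \emph{convex}, with weight $1$, if it joins the two corners of lower degree. Otherwise it is \emph{reflex}, with weight $-1$. We denote by $L'$ the smoothed system. For $L'$, the function $n$ has no saddle.
\item Three disjoint finite sets $R,P,P'\subset\Sigma\setminus L'$, and a covering $Y$ of degree $n$ spanning $L'$ and punctured at their union. The set $P'$ is empty, except in type $A$, and in type $A'$ with $\Sigma$ orientable.
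\item A \emph{filling} at each marked point, taken from Table~\ref{tab:fillings}.
\end{enumerate}
\end{definition}

\begin{table}[h]
\centering
\renewcommand\arraystretch{1.25}
\begin{tabular}{|c|c|c|l|c|c|}
\hline Set & Type & Monodromy & Filling & Weight & Defect\\
\hline $R$ & all & arbitrary & a capping $\kappa$ with $\df\kappa\ge1$ & $\sgn\kappa$ & $\df\kappa$\\
\hline $P$ & all & transposition & a simple branch point & $-1$ & $1$\\
$P$ & $B,C,D$ & trivial & a cross-cap on one sheet & $1/2$ & $1$\\
\hline $P'$ & $A$ & trivial & a handle on an ordered pair of sheets & $\epsilon\epsilon'/2$ & $2$\\
$P'$ & $A'$ & trivial & a puncture on one sheet & $-\epsilon$ & $1$\\
\hline
\end{tabular}
\caption{The fillings. The two sheets of a handle may coincide, and $\epsilon,\epsilon'$ are the signs of the chosen sheets.}
\label{tab:fillings}
\end{table}

These data define a surface $X$ and a continuous map $X\to\Sigma$. At a point of $R$, glue the matched circles of $Y$ by the involution given by $\kappa$, and fill the other circles with discs. At a point of $P\cup P'$, fill all the circles with discs, and add the cross-cap, handle or puncture on the chosen sheets. Finally, at each $v\in\Tc$, attach a band to the two boundary arcs near $v$, in the way that turns them back into the two crossing strands. We call this band a \emph{twist}. Apart from the punctures, the boundary of $X$ parametrizes $L$. In the unitary types, $X$ is oriented. By \eqref{eq:RH},
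\begin{equation}\label{eq:chi}
\chi(X)=\sum_Fn_Fe_F-|\Tc|-\sum_{x\in R\cup P\cup P'}\df(x).
\end{equation}
Here and below, $F$ runs over the regions of $L'$, and $a_F$ is the total area of the regions of $L$ that form $F$. We put $\area(X)=\sum_Fn_Fa_F$ and $\deg(X)=\|n\|$.

Let $r_F,b_F,b_F'$ be the numbers of points of $R,P,P'$ in $F$. For each value of these numbers we fix the positions of the points once and for all; the choice is immaterial by isotopy. Let $\Rc(L)$ be the resulting set of strings, up to isomorphisms of $Y$ that preserve the fillings. Let $\Rc_n(L)$ be the subset with degree function $n$.

Let $(s_v)_{v\in\Tc}$ be independent exponential random variables of mean $1$. At each $v\in\Tc$, add $s_v$ to the area of each of the two corners of higher degree, and subtract it from each of the other two. Call $a_F(s)$ the resulting signed areas. They satisfy
\begin{equation}\label{eq:shift}
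\sum_Fn_Fa_F(s)=\area(X)+2\sum_{v\in\Tc}s_v.
\end{equation}
Let $\wt(X)$ be the product of the weights of the smoothings and of the fillings. In type $A'$ with $\Sigma$ orientable, we include in $\wt(X)$ the factor $\theta_{|P'|}$, where $\theta_j=\sum_{q\in\Z}q^je^{-tq^2/2}$. The weight of the string is
\begin{equation}\label{eq:rho}
\rho(X)=\frac{\wt(X)}{|\Aut X|}\;\E\bigg[\prod_F\binom{e_F}{r_F}\frac{a_F(s)^{b_F}}{b_F!}\,\frac{a_F^{b'_F}}{b'_F!}\bigg],
\end{equation}
where $\Aut X$ is the group of automorphisms of $Y$ that preserve the fillings.

The generalized binomial coefficient $\binom{e_F}{r}$ is the compactly supported Euler characteristic of the space of $r$-point subsets of $F^+$, and $a^b/b!$ is the volume of a space of $b$-point subsets. A sum against $\rho$ is thus an integral over a Hurwitz space, in which the points of $R$ are integrated against the Euler characteristic and the others against the area.

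\subsubsection{Fixed degree}

Let $W_n(L)$ be the part of the series \eqref{eq:DS} coming from the labellings with sizes $n$.

\begin{theorem}[Fixed degree]\label{thm:exact}
On any closed surface, for any degree function $n$ and any $N\ge N_n$,
\[
W_n(L)=\sum_{X\in\Rc_n(L)}\rho(X)e^{-\frac12\area(X)}\nu^{\chi(X)},
\]
and the series converges absolutely.
\end{theorem}

\subsubsection{Cutoffs on degree and on Euler characteristic}

\begin{theorem}\label{thm:main}
Assume that $\chi(\Sigma)\le0$. For all $N\ge4$ and $p\ge0$,
\begin{align}
\Big|W(L)-\sum_{\deg(X)+1\le\frac12\sqrt N}\rho(X)e^{-\frac12\area(X)}\nu^{\chi(X)}\Big|&\le Ce^{-c\sqrt N},\label{eq:cutdeg}\\
\Big|W(L)-\sum_{\chi(X)\ge-p}\rho(X)e^{-\frac12\area(X)}\nu^{\chi(X)}\Big|&\le\frac{C^{p+1}(2p)!}{N^{p+1}}.\label{eq:cutchi}
\end{align}
Both sums run over $X\in\Rc(L)$ and converge absolutely.
\end{theorem}

On a torus without loops we have $e_F=0$, so only strings with $R=\varnothing$ contribute. The cross-caps, handles and punctures then give the Taylor series of the functions $\Phi_{t,N}$ of \cite{LM}.

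\subsection{Proof of Theorems~\ref{thm:exact} and~\ref{thm:main}}

For each monodromy, sum the quantity $(\text{weight})\times\nu^{-\text{defect}}$ over the possible fillings. By \eqref{eq:Omega} and Table~\ref{tab:fillings}, we obtain the central elements
\begin{equation}\label{eq:local}
z_R=\Omega-1,\qquad z_P=\frac{-K+\eta n/2}{\nu}=\frac{n-c^0}2,\qquad z_{P'}=\begin{cases}w^2/(2N^2)&\text{in type }A,\\-w/N&\text{in type }A'.\end{cases}
\end{equation}
Let $z_R^+,z_P^+,z_{P'}^+$ be defined in the same way from the absolute values of the terms. On a set of cardinality $n$ with $4n^2\le N$, the sums of their coefficients are at most
\begin{equation}\label{eq:norms}
\tfrac12,\qquad\tfrac{n^2}{2N}\le\tfrac18,\qquad1,
\end{equation}
respectively. The first bound is Lemma~\ref{lem:cappings} and the others are immediate. In particular $\frac12\le\Omega(\lambda)\le\frac32$.

Define $\rho^+(X)\ge|\rho(X)|$ by modifying \eqref{eq:rho} as follows. Take absolute values of all the weights, of the binomial coefficients, and of $q$ in $\theta_j$, and add $s_v$ to all four corners at $v$.

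\begin{lemma}\label{lem:majorant}
For $N\ge N_n$,
\begin{equation}\label{eq:maj1}
\sum_{X\in\Rc_n(L)}\rho^+(X)N^{\chi(X)}\le C\sum_{L'}\sum_{\lambda\in\Lambda_n}|W_\lambda(L')|<\infty,
\end{equation}
where $L'$ runs over the allowed smoothings. If $\chi(\Sigma)\le0$, then
\begin{equation}\label{eq:maj2}
\sum_{X\in\Rc_n(L)}\rho^+(X)N_n^{\chi(X)}\le Ce^{C\sqrt{\|n\|}}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $L'$ and the numbers of marked points. Use \eqref{eq:chi}, and apply Proposition~\ref{prop:count} to $L'$ with the elements $z^+$. The powers of $\omega$ combine with $N^{\sum n_Fe_F}$ into
\[
\prod_FN^{n_Fe_F}|\omega(\lambda_F)|^{-e_F}=\prod_F\Omega(\lambda_F)^{-e_F}\le C,
\]
since the $e_F$ are bounded independently of $n$. The eigenvalues of the $z^+$ are bounded by \eqref{eq:norms}. It remains to sum over the numbers of points. The sum over $r_F$ gives $\sum_r|\binom{e_F}r|2^{-r}\le2^{|e_F|}$. The sums over the $b_F$ give at most $\E[\exp(\frac18(t+4\sum_vs_v))]\le C$. The sums over the $b'_F$ give at most $e^t$ in type $A$, and $\sum_qe^{-tq^2/2+t|q|}$ in type $A'$. This proves \eqref{eq:maj1}.

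For \eqref{eq:maj2}, take $N=N_n$. The left-hand side is the same in types $B,C,D$, so we may use $\SO(N_n)$ for all three. Lemma~\ref{lem:apriori} gives $|W_\lambda(L')|\le N_n^C$. The number of partitions of $m$ is at most $e^{\pi\sqrt{2m/3}}$, so $|\Lambda_n|\le Ce^{C\sqrt{\|n\|}}$. The bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
\emph{Step 1: charges.} In type $A'$, suppose that $W_\lambda(L)\ne0$. Two adjacent labels, read with coherent orientations, differ in at most one entry. Each has at least $3N/4$ entries equal to its charge, so their charges agree. If $\Sigma$ is orientable, the charge is a constant $q$, and $W_\lambda(L)$ does not depend on it because $\prod_f\det h_{\partial f}=1$. If $\Sigma$ is not orientable, then $q=-q=0$.

In type $A$, the integrand of $W_\lambda$ has degree at most $2\|n\|+1<N$ in the entries of each edge variable and their conjugates. Its integral over $\SU(N)$ therefore equals its integral over $\U(N)$, with zero charges. So in every type, Lemma~\ref{lem:MM} holds for $\lambda\in\Lambda_n$ with $c^0$ in place of $c_2$. By \eqref{eq:casimir},
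\[
W_n(L)=\sum_{\lambda\in\Lambda_n}\Phi(\lambda)\,e^{-\frac12\sum_fa_fc^0(\lambda_f)}W_\lambda(L).
\]
Here, with $y=\sum_fa_fz_{P'}(\lambda_f)$, we have $\Phi=e^y$ in type $A$, $\Phi=\sum_j\theta_jy^j/j!$ in type $A'$ with $\Sigma$ orientable, and $\Phi=1$ in the other cases.

\emph{Step 2: saddles.} At $v\in\Tc$, number the faces so that $f_2$ and $f_4$ have the higher degree, and put
\[
D_v=\tfrac12\big(c^0(\lambda_{f_2})+c^0(\lambda_{f_4})-c^0(\lambda_{f_1})-c^0(\lambda_{f_3})\big).
\]
The sizes contribute $1$ to this sum, so \eqref{eq:local} and \eqref{eq:norms} give $|D_v-1|\le\frac12$. Hence $D_v^{-1}=\int_0^\infty e^{-s_vD_v}ds_v$. In Lemma~\ref{lem:MM}, the smoothing $L^{13}$ is convex and $L^{24}$ is reflex. Applying the lemma at each saddle in turn, we get
\[
e^{-\frac12\sum_fa_fc^0(\lambda_f)}W_\lambda(L)=\nu^{-|\Tc|}\sum_{L'}(-1)^{\#\mathrm{reflex}}\,W_\lambda(L')\int_{\R_+^\Tc}\prod_Fe^{-\frac12a_F(s)c^0(\lambda_F)}\,ds.
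\]
By \eqref{eq:shift} and \eqref{eq:local}, the integral equals $e^{-\frac12\sum_Fn_Fa_F}\,\E\big[\prod_Fe^{a_F(s)z_P(\lambda_F)}\big]$.

\emph{Step 3: coverings.} For each region $F$ of $L'$, insert the identity
\[
1=\omega(\lambda_F)^{-e_F}\,\nu^{n_Fe_F}\sum_{r\ge0}\binom{e_F}{r}z_R(\lambda_F)^r,
\]
which holds because $|z_R(\lambda_F)|\le\frac12$. Expand $\Phi$ and the exponentials $e^{a_F(s)z_P}$ in power series. The term of order $(r_F,b_F,b'_F)_F$ is a multiple of the right-hand side of \eqref{eq:count} for $L'$, with $z_R$, $z_P$, $z_{P'}$ at the points of $R$, $P$, $P'$. Proposition~\ref{prop:count} turns it into a sum over coverings, and \eqref{eq:local} into a sum over coverings with fillings. By \eqref{eq:chi}, the total power of $\nu$ is $\chi(X)$. The remaining factors are $e^{-\area(X)/2}$ and $\rho(X)$. All rearrangements are justified by Lemma~\ref{lem:majorant} and the bounds in its proof.
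\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: cutoff on degree.} Let $\lambda$ satisfy $W_\lambda(L)\ne0$. If all its sizes are at most $\frac12\sqrt N-1$, they form a degree function $n$ with $N_n\le N$. Indeed, by Section~\ref{sec:traceless}, tensoring with $V$ or $V^*$ changes the parity of the size in this range. By Theorem~\ref{thm:exact}, these labellings give exactly the sum in \eqref{eq:cutdeg}.

For the other labellings, choose a face $f_0$ of area $a>0$. By Lemma~\ref{lem:apriori} and \eqref{eq:basic}, their contribution is at most
\[
N^C\sum_{|\mu|\ge\frac12\sqrt N-C}e^{-\frac a2c_2(\mu)}\le N^Ce^{-\frac a8(\frac12\sqrt N-C)}\Tr(e^{\frac a4\Delta_{G_N}})\le Ce^{-c\sqrt N}.
\]

\emph{Step 2: cutoff on Euler characteristic.} A string of $\Rc_n(L)$ belongs to exactly one of the two sums if $N\ge N_n$ and $\chi(X)\le-p-1$, or if $N<N_n$ and $\chi(X)\ge-p$. In both cases,
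\[
N^{\chi(X)}\le N_n^{\chi(X)}(N_n/N)^{p+1}.
\]
At most $C$ degree functions have $\|n\|=m$, and their strings have area at least $t(m-C)$. By \eqref{eq:maj2}, all these strings contribute in absolute value at most
\[
\frac C{N^{p+1}}\sum_{m\ge0}(2m+2)^{2p+2}e^{C\sqrt m-\frac t2m}\le\frac{C^{p+1}(2p)!}{N^{p+1}}.
\]
This also proves absolute convergence. Finally $e^{-c\sqrt N}\le(2p+2)!\,(c\sqrt N)^{-2p-2}$, so \eqref{eq:cutdeg} implies \eqref{eq:cutchi}.
\end{proof}

\section{Applications: fluctuations, boundaries and Gromov--Witten theory}

We give three applications. The first uses the local form of the weights \eqref{eq:rho}. The other two use the description of characters and dimensions by cappings.

\subsection{Cumulants and connected strings}

\begin{proof}[Proof of Theorem~\ref{thm:cumulants}]
For $J\subset\{1,\ldots,k\}$, let $L_J$ be the corresponding subsystem, with the induced areas. Let $\mathcal W_J$ be the sum of $\rho(X)e^{-\area(X)/2}\nu^{\chi(X)}$ over $\Rc(L_J)$, and let $\mathcal C_J$ be the same sum over connected strings. By \eqref{eq:chi}, $\chi(X)\le\deg(X)\chi(\Sigma)+C\le C$. So $\mathcal W_J$ and $\mathcal C_J$ are formal Laurent series in $1/\nu$, and their coefficients converge absolutely by Theorem~\ref{thm:main}. We claim that for $j\in J$,
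\begin{equation}\label{eq:recursion}
\mathcal W_J=\sum_{I:\ j\in I\subset J}\mathcal C_I\,\mathcal W_{J\setminus I}.
\end{equation}
Strings spanning $\varnothing$ have $\chi\le0$. Those with $\chi=0$ have positive weights and include the empty string. Hence $\mathcal W_\varnothing$ is invertible, and the moments of the Wilson loops have the asymptotic expansions $\mathcal W_J/\mathcal W_\varnothing$. After division by $\mathcal W_\varnothing$, \eqref{eq:recursion} is the recursion that defines cumulants from moments. It therefore suffices to prove the claim.

\emph{Step 1: decomposition.} Write a string spanning $L_J$ as $X_1\sqcup X_2$, where $X_1$ is the component bounded by $\ell_j$. Let $I$ be the set of loops that bound $X_1$. Each twist and each point of $P\cup P'$ belongs to exactly one of the two parts. A point of $R$ has positive defect in one of them or in both.

Conversely, take degree functions $n_1,n_2$ and smoothings $L_1',L_2'$ for $L_I$ and $L_{J\setminus I}$. Then $n_1+n_2$ is a degree function for $L_J$ whose saddles are those of $n_1$ and those of $n_2$, and $L'=L_1'\cup L_2'$ is a smoothing for it. We fix these data and the variables $s_v$.

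\emph{Step 2: common regions.} Let $\Psi_1(R,P,P')$ be the sum of $\wt(X_1)\nu^{\chi(X_1)}/|\Aut X_1|$ over the connected strings with data $n_1,L_1'$ and with the given marked points. Define $\Psi_2$ in the same way, without connectedness. The function $\Psi_i$ depends only on the numbers of points in the regions of $L_i'$.

Each region $F_i$ of $L_i'$ is cut into regions $F$ of $L'$, and $F_i^+$ is the disjoint union of the corresponding sets $F^+$. So $e_{F_i}$ and $a_{F_i}$ are the sums of the $e_F$ and of the $a_F$. The same holds for $a_{F_i}(s)$, because the four corrections at a twist of the other system cancel. By the Vandermonde and binomial identities, the sum of $\Psi_i$ against the coefficients in \eqref{eq:rho} may be computed with the regions of $L'$.

\emph{Step 3: product.} The weighted number of strings $X_1\sqcup X_2$ with marked points $(R,P,P')$ is the sum of $\Psi_1(R_1,P_1,P_1')\Psi_2(R_2,P_2,P_2')$ over $R=R_1\cup R_2$, $P=P_1\sqcup P_2$ and $P'=P'_1\sqcup P'_2$. In each region we have
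\[
\frac{a^{b_1}}{b_1!}\frac{a^{b_2}}{b_2!}=\binom{b_1+b_2}{b_1}\frac{a^{b_1+b_2}}{(b_1+b_2)!}
\]
and
\[
\binom e{r_1}\binom e{r_2}=\sum_r\binom er\,\#\big\{(R_1,R_2):R_1\cup R_2=\{1,\ldots,r\},\ |R_i|=r_i\big\}.
\]
The second identity is clear for integers $e\ge0$, and is polynomial in $e$. The sum over $X_1\sqcup X_2$ is therefore the product of the sums over $X_1$ and over $X_2$. These two factors depend on disjoint sets of variables $s_v$, and the area is additive. Taking expectations and summing over the data gives \eqref{eq:recursion}.
\end{proof}

Type $A'$ is excluded because the factor $\theta_{|P'|}$ couples the components. By Remark~\ref{rmk:graph}, the following consequences apply to all loops drawn in an embedded graph. Write $\mathcal C^{\chi}(L)$ for the sum of $\rho(X)e^{-\area(X)/2}$ over the connected strings of Euler characteristic $\chi$.

\begin{corollary}\label{cor:clt}
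Assume that $\chi(\Sigma)\le0$. In types $A,B,C,D$:
\begin{enumerate}
\item $\frac1N\Tr(h_\gamma)$ converges in $L^2$ to the sum over discs $\mathcal C^1(\gamma)$.
\item The variables $\Tr(h_\gamma)-\E[\Tr(h_\gamma)]$ converge jointly in distribution to a centred Gaussian family $(\zeta_\gamma)$ with $\overline{\zeta_\gamma}=\zeta_{\gamma^{-1}}$. The covariance $\E[\zeta_\gamma\zeta_{\gamma'}]$ is the sum over annuli $\mathcal C^0(\gamma,\gamma')$.
\item Let $A_\chi$ be the least area of a connected string of Euler characteristic $\chi$ spanning $L$. If all areas are multiplied by $u\ge1$, then $|\mathcal C^\chi(L)|\le C_\chi u^{C-\chi}e^{-uA_\chi/2}$.
\end{enumerate}
In every type, $\E[|\Tr(h_\gamma)|^2]=O(1)$ if $\gamma$ is not contractible.
\end{corollary}

\begin{proof}
A connected surface with $k$ boundary circles has $\chi\le2-k$. Equality holds only for a disc if $k=1$, and only for an annulus if $k=2$. So the cumulants of order $k\ge3$ tend to $0$, and the first two assertions follow from Theorem~\ref{thm:cumulants}.

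For the third, \eqref{eq:chi} gives $|P|+|P'|\le C-\chi$. The scaling thus multiplies $\rho^+(X)$ by at most $u^{C-\chi}$, and $e^{-\area(X)/2}$ by at most $e^{-(u-1)A_\chi/2}$. The sum for $u=1$ converges by \eqref{eq:maj2}.

Finally, if $\gamma$ is not contractible, no string spanning $(\gamma,\gamma^{-1})$ contains a disc bounded by one of the loops. A component that meets neither loop has $\chi\le0$ by \eqref{eq:chi}. Hence $\chi(X)\le0$ for all strings, and we apply Theorem~\ref{thm:main}.
\end{proof}

The last assertion implies the vanishing of the master field on non-contractible loops. For $\U(N)$ and $\SU(N)$ in genus $g\ge2$, this was proved by Dahlqvist \cite{Dah} by means of Dehn's algorithm. As an example of the second assertion, take a simple non-contractible loop on the torus. The annuli between two parallel copies of it are the flat one, and two of area $jt$ for each $j\ge1$. The limiting variance is $1+2\sum_{j\ge1}e^{-jt/2}=\coth(t/4)$.

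\subsection{Surfaces with boundary and the plane}\label{sec:boundary}

We regard a surface with boundary as a closed surface $\Sigma$ with holes away from $L$. Prescribing the holonomy $U_y$ around a hole $y$, up to conjugation, inserts the factor $\chi_{\lambda_{f(y)}}(U_y)/d_{\lambda_{f(y)}}$ in the series \eqref{eq:DS}. A free boundary forces the label of its region to be trivial \cite{Lev10,Lev26}. The plane is the sphere with one free boundary.

In the presence of prescribed holonomies, we modify Definition~\ref{def:string} as follows. The covering is also punctured at each hole $y$. The filling there is an arbitrary capping $\kappa$, with defect $\df\kappa$ and weight
\[
\sgn\kappa\prod_{\text{discs}}\tfrac1N\Tr(U_y^{\pm l}).
\]
Equivalently, each disc is a boundary circle of $X$ with weight $\Str(U_y^{\pm l})$. In the binomial coefficient of \eqref{eq:rho}, the number $e_F$ is decreased by the number of holes in $F$.

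\begin{theorem}\label{thm:boundary}
\begin{enumerate}
\item In types $A,B,C,D$, if the closed surface has $\chi(\Sigma)\le0$, then Theorem~\ref{thm:main} holds with prescribed holonomies. The constants do not depend on the $U_y$.
\item In every type, on any surface whose boundary is nonempty and free, and for $N$ large enough,
\[
W(L)=\sum_X\rho(X)e^{-\frac12\area(X)}\nu^{\chi(X)}.
\]
The sum converges absolutely and runs over the strings of degree zero on the regions that contain a hole. In type $A'$ there are no punctures and no factor $\theta_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the first part, put $\Omega_U=\nu^{-n}\sum_\sigma\Str_{H_S}(\sigma U)\sigma^{-1}$. By \eqref{eq:weyl},
\[
\chi_\lambda(U)/d_\lambda=\Omega_U(\lambda)/\Omega(\lambda).
\]
By \eqref{eq:littlewood}, $\Omega_U$ is the central element produced by the new filling. In Step 3 of the proof of Theorem~\ref{thm:exact}, we use the numerator as the element $z_y$, and the denominator lowers by one the exponent of the binomial series. The coefficients of $\Omega_U$ are dominated by those of $1+z_R^+$, and $|\chi_\lambda(U)|\le d_\lambda$. So Lemma~\ref{lem:majorant} and the proof of Theorem~\ref{thm:main} apply uniformly in the $U_y$.

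For the second part, Lemma~\ref{lem:apriori} shows that all the sizes are at most $C$, and in type $A'$ the charge vanishes. Hence $W(L)$ is a sum over finitely many degree functions, and the proof of Theorem~\ref{thm:exact} applies to each of them once $N$ is large.
\end{proof}

\begin{remark}
Two planar examples illustrate the weights. First take $\U(N)$ and a loop with one crossing, which winds twice around a region of area $a$ and once around a region of area $a'$. These regions have $e_F=1$ and $e_F=0$. The inner one must contain an odd number of simple branch points, at most one of which lies in $R$. We recover the classical value
\[
W=e^{-a-a'/2}\big(N\cosh(a/N)-N^2\sinh(a/N)\big).
\]
Next take $\SO(N)$ and a figure eight of total area $a$. The crossing is a saddle. The convex twist gives a disc and the reflex twist a M\"obius band, and both may carry cross-caps. Thus
\[
W=(N-1)e^{-a/2}\,\E\big[e^{(a+2s)/(2N)}\big]=Ne^{-\frac a2(1-1/N)},
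\]
which is the expected trace of the Brownian motion on $\SO(N)$ at time $a$.
\end{remark}

\subsection{Yang--Mills/Gromov--Witten duality in every genus}

Let $\Sigma$ be a Riemann surface of genus $g\ge1$. The algebra $\Lambda^*$ of shifted symmetric functions is freely generated by the regularized power sums $\mathbf p_j$. Put $\tau_j=\mathbf p_{j+1}/(j+1)!$, so that $\tau_1=K$. Let $\langle\cdot\rangle_d$ be the linear form on $\Lambda^*$ that sends $\tau_{j_1}\cdots\tau_{j_m}$ to the corresponding disconnected stationary Gromov--Witten invariant of $\Sigma$ in degree $d$. Okounkov and Pandharipande \cite[(0.25)]{OP} proved that
\begin{equation}\label{eq:GWH}
\langle\varphi\rangle_d=\sum_{\alpha\vdash d}\Big(\frac{\dim\alpha}{d!}\Big)^{2-2g}\varphi(\alpha),\qquad\varphi\in\Lambda^*.
\end{equation}

For a partition $\mu$, consider the sum of the permutations of cycle type $\mu$ of all the subsets of $S$ of cardinality $|\mu|$. Its eigenvalue $\mathbf f_\mu$ belongs to $\Lambda^*$ \cite{KO,OP}. Removing from each capping its discs of length one, we rewrite \eqref{eq:Omega} as
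\[
\Omega=\sum_\mu\mathbf f_\mu\sum_\kappa\sgn\kappa\;\nu^{-\df\kappa}.
\]
Here $\kappa$ runs over the cappings of a fixed permutation of type $\mu$ that have no disc of length one. Such a capping has $\df\kappa\ge|\mu|/2$. So $\Omega$ is an explicit element of $\Lambda^*[[1/\nu]]$ with constant term $1$. In the unitary types, the same formula with pairs of partitions gives an element of $(\Lambda^*\otimes\Lambda^*)[[1/N]]$, and we write $\langle\cdot\rangle_{d,d'}=\langle\cdot\rangle_d\otimes\langle\cdot\rangle_{d'}$.

\begin{corollary}\label{cor:gw}
For $g\ge1$ and $t>0$, the asymptotic expansion of $Z$ in types $B,C,D$ is
\[
\sum_{d\ge0}\big(e^{-\frac t2}\nu^{2-2g}\big)^d\,e^{\frac{td}{2\nu}}\,\Big\langle\Omega^{2-2g}e^{-\frac t\nu\tau_1}\Big\rangle_d.
\]
In the unitary types, it is
\[
\sum_{d,d'\ge0}\big(e^{-\frac t2}N^{2-2g}\big)^{d+d'}\,\Phi(d-d')\,\Big\langle\Omega^{2-2g}e^{-\frac tN(\tau_1\otimes1+1\otimes\tau_1)}\Big\rangle_{d,d'},
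\]
where $\Phi(w)=e^{tw^2/(2N^2)}$ in type $A$ and $\Phi(w)=\sum_{q\in\Z}e^{-tq^2/2-tqw/N}$ in type $A'$. Each summand is to be expanded in powers of $1/N$. For $g\ge2$, each coefficient involves finitely many Gromov--Witten invariants.
\end{corollary}

\begin{proof}
For a constant labelling we have \cite{Wit}
\[
W_\lambda(\varnothing)=d_\lambda^{2-2g}=\Big(\frac{\dim M_\lambda}{|\Aut S|}\Big)^{2-2g}\big(\nu^n\Omega(\lambda)\big)^{2-2g}.
\]
By \eqref{eq:casimir} and \eqref{eq:GWH}, the terms of total degree $n$ in the statement form the expansion of $W_n(\varnothing)$. By Theorems~\ref{thm:exact} and~\ref{thm:main}, the expansion of $Z$ is the coefficientwise sum of these expansions.
\end{proof}

The case $g=1$ is due to Lemoine and Ma\"ida \cite{LM}. For the unitary groups in genus $g\ge2$, the expansion of $Z$ in terms of symmetric groups is due to Dahlqvist \cite{Dah}, and a Gromov--Witten description of the chiral theory was proposed in \cite{BT}.

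\appendix
\section{Estimates on Casimir numbers and cappings}

We prove here the two elementary bounds used above. The first is a variant of the lower bounds in \cite[\S2.3]{LM}.

\begin{lemma}\label{lem:casimir}
Every $\lambda\in\widehat G_N$ satisfies $c_2(\lambda)\ge\frac12|\lambda|$.
\end{lemma}

\begin{proof}
In type $A'$, $Nc_2(\lambda)=\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j)$. In type $A$ one subtracts $\frac1N(\sum_i\lambda_i)^2$, which is at most $\sum_i\lambda_i^2$. In both cases,
\[
Nc_2(\lambda)\ge\frac12\sum_j\sum_i|\lambda_i-\lambda_j|\ge\frac N2|\lambda|.
\]
In the other types, let $r\le N/2$ be the rank. Then $Nc_2(\lambda)\ge\sum_{i\le r}\big(\lambda_i^2+|\lambda_i|(N-2i)\big)$. The sequences $|\lambda_i|$ and $N-2i$ are nonincreasing. By Chebyshev's sum inequality, the right-hand side is at least $|\lambda|+(N-r-1)|\lambda|\ge\frac N2|\lambda|$.
\end{proof}

\begin{lemma}\label{lem:cappings}
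If $|S|=n$ and $4n^2\le N$, then $\sum_{\sigma,\kappa}N^{-\df\kappa}\le\frac32$.
\end{lemma}

\begin{proof}
There are at most $n!/(n-2j)!\le n^{2j}$ ways to choose a matching with $j$ pairs together with a permutation of the matched elements that preserves it. These elements contribute $2j$ to the defect. The permutations of the other $m=n-2j$ elements contribute at most
\[
\sum_{\sigma\in S_m}N^{\#\mathrm{cycles}(\sigma)-m}=\prod_{i<m}\Big(1+\frac iN\Big)\le e^{n^2/(2N)}.
\]
The total is at most $e^{n^2/(2N)}(1-n^2/N^2)^{-1}\le\frac{16}{15}e^{1/8}<\frac32$.
\end{proof}

\end{document}
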